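# Wave operators on $L^p$ under the optimal decay of the potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H=-\Delta+V$ on $\mathbb R^n$, $n\ge3$, with $|V(x)|\lesssim\langle x\rangle^{-\beta}$. For $\beta>(n+1)/2$ we determine all $p\in[1,\infty]$ for which the wave operators, cut off at any finite energy, are bounded on $L^p$. Every behaviour at zero energy is allowed, and no cutoff is needed when $n=3$. The result fails for $\beta=(n+1)/2$.

## 1. Introduction

Let $V$ be real, $W_\pm=\text{s-}\lim_{t\to\pm\infty}e^{itH}e^{it\Delta}$ and $|\nabla|=\sqrt{-\Delta}$. We call $T$ bounded on $L^p$ if $\|Tf\|_p\lesssim\|f\|_p$ for $f\in L^1\cap L^\infty$. If $T$ is bounded on $L^2$, this estimate extends to $L^2\cap L^p$ by truncation.

Let $Z$ be the space of solutions of $H\psi=0$ with $|\psi|\lesssim\langle x\rangle^{2-n}$, and let $\mathcal E=\ker_{L^2}H$. For $\beta>2$ we have $\mathcal E\subset Z$. There is a *resonance* if $Z\ne\mathcal E$, which requires $n\le4$.

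For $\psi\in Z$, let $\ell(\psi)\le\infty$ be the least degree of a homogeneous harmonic polynomial $Y$ with $\int YV\psi\neq0$. Lemma 2.1 shows that this makes sense. Put $\ell=\min_{\psi\in\mathcal E}\ell(\psi)$, so that $\ell=\infty$ if $\mathcal E=\{0\}$.

### Previous results

- **Eigenvalue without resonance.** Cheng, Miao and Yao [CMY] found the exact range of $p$ at small energies for $\beta>n+4$. They built on work of Yajima [Y2, Y3], Goldberg–Green [GG] and Erdoğan–Green–LaMaster [EGL].
- **Resonance.** For rapidly decaying $V$, the range is $1<p<3$ if $n=3$ [Y3] and $1<p\le2$ if $n=4$ [Y4]. The failure at $p=1$ for $n=4$ is proved in [CMY] for $\beta>10$.
- **Regular threshold, $Z=\{0\}$.** For large potentials and $n\geq 4$, the results I know of need $\beta>n+2$ or more [Y1, FY, EG]. For $n=3$, the theorem of Beceanu and Schlag [BS] covers $\beta>5/2$. It corrects [B], where a scaling-critical class was claimed.

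### New results

**Theorem A.** Let $n\ge3$ and $\beta>(n+1)/2$. Let $T=W_\pm\chi(|\nabla|)$, where $\chi\in C_c^\infty([0,\infty))$ equals $1$ near $0$. If $n=3$, one may also take $T=W_\pm$.

1. If there is no resonance, $T$ is bounded on $L^p$ for $1\le p\le2$. For $2<p\le\infty$, it is bounded if and only if $\mathcal E\subset L^{p'}$. The exact range is therefore

   | $\ell=0$ (only for $n\ge5$) | $\ell=1$ | $\ell=2$ | $\ell\ge3$ |
   |---|---|---|---|
   | $1\le p<n/2$ | $1\le p<n$ | $1\le p<\infty$ | $1\le p\le\infty$ |

   For $\ell=0,1$, $T$ is also bounded on the critical Lorentz space $L^{n/(2-\ell),1}$.
2. If there is a resonance, the exact range is $1<p<3$ for $n=3$ and $1<p\le2$ for $n=4$. In both cases $T$ is of weak type $(1,1)$.

**Theorem B.** For every $n\ge3$ there is a smooth real radial $V$ such that:

- $\partial^\alpha V=o(|x|^{-(n+1)/2})$ for all $\alpha$;
- $H\ge-\Delta/2$ and $Z=\{0\}$;
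- for every $\chi$ as above, $W_\pm\chi(|\nabla|)$ is unbounded on both $L^1$ and $L^\infty$.

Thus the hypotheses $\beta>n+4$ and $\beta>10$ of [CMY] are replaced by the best possible one. The decay is improved in the regular case as well. I have not found the weak-type and Lorentz bounds in the literature. For $n\ge4$ the cutoff cannot be removed under a decay assumption alone [EGG].

The main new tool is an $L^1$ estimate for waves emitted from a light cone (§3). We propagate it through all orders of scattering in a weighted Wiener algebra (§4), following an idea of Beceanu and Goldberg [BG]. At zero energy we use the orthogonality of $\operatorname{Ran}W_\pm$ to $\mathcal E$ in place of high-order resolvent expansions.

## 2. Preliminaries

By complex conjugation it suffices to treat $W=W_-$. Put
$$a=\tfrac{n-1}2,\qquad g(r)=r^{2-n}+r^{-a},\qquad\langle f,h\rangle=\int fh,\qquad \hat x=x/|x|.$$
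Until §9 we assume $\beta>a+1$ and fix $0<\delta<\min(\frac12,\beta-a-1)$. The exponent $N$ is arbitrarily large.

Let $G^\pm_\lambda=(-\Delta-\lambda^2\mp i0)^{-1}$, $G_0=(-\Delta)^{-1}$ and $E_\lambda=(G^+_\lambda-G^-_\lambda)/(\pi i)$. We use the same letters for their convolution kernels. Then $\varphi(|\nabla|)=\int_0^\infty\varphi(\lambda) E_\lambda\,\lambda\, d\lambda$. The Hankel function formula gives, with $r=|x|$,
$$|\partial_\lambda^k(e^{\mp i\lambda r}G^\pm_\lambda(x))|\lesssim\lambda^{-k}r^{2-n}(1+\lambda r)^{a-1}.\tag{2.1}$$
The same holds for $\nabla G_\lambda^\pm$ with an extra factor $\lambda+1/r$.

Recall that $\int|x-z|^{-k}\langle z\rangle^{-s}dz\lesssim\langle x\rangle^{-t}$ if $0\le t\le k<n$ and $t<k+s-n$. In particular,
$$\int g(|x-z|)\langle z\rangle^{-\beta-s}dz\lesssim\langle x\rangle^{-\min(a,s+\delta)}\qquad(s\ge-\delta).\tag{2.2}$$

By (2.2) and Arzelà–Ascoli, $G_\lambda^+V$ is compact on $L^\infty$. By iterating (2.2), elements of $\ker(1+G^+_\lambda V)$ are $O(\langle x\rangle^{-a})$. For $\lambda>0$ they vanish by the Agmon–Kato theory [A], so $1+G_\lambda^+V$ is invertible on $L^\infty$. The usual stationary formula reads
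$$W\varphi(|\nabla|)=\int\varphi\,(1+G^+_\lambda V)^{-1}E_\lambda\,\lambda\,d\lambda=\varphi(|\nabla|)-\int\varphi\, G_\lambda^+V(1+G^+_\lambda V)^{-1}E_\lambda\,\lambda\,d\lambda\tag{2.3}$$
for $\varphi\in C_c^\infty(0,\infty)$.

**Lemma 2.1.** $Z$ is the kernel of $1+G_0V$ in $L^\infty$, and $\mathcal E\subset Z$. If $\psi\in Z$ and $l=\ell(\psi)<\infty$, then $\psi=|x|^{2-n-l}(Y_l(\hat x)+o(1))$ with a spherical harmonic $Y_l\ne0$. If $\ell(\psi)=\infty$, then $\psi$ decays rapidly.

*Proof.* If $H\psi=0$ and $\psi\to0$ at infinity, then $\psi+G_0V\psi=0$ by Liouville's theorem. Local elliptic estimates show that this applies to $\psi\in\mathcal E$.

Suppose $|f|\lesssim\langle x\rangle^{-s}$ with $s>2$ not an integer. Expanding $|x-y|^{2-n}$ for $|y|<|x|/2$ gives
$$G_0f(x)=\sum_{0\le j<s-n}|x|^{2-n-j}Y_j(\hat x)+O(|x|^{2-s}).$$
Here $Y_j=0$ exactly when the harmonic moments of $f$ of degree $j$ vanish. Apply this repeatedly to a bounded solution of $\psi=-G_0V\psi$. Each step improves the decay exponent by at least $\delta$, until a nonzero $Y_j$ appears. All moments used up to that point converge absolutely. ∎

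The table in Theorem A follows from this lemma and the criterion $\mathcal E\subset L^{p'}$. For $n=3,4$ the lemma also gives $\mathcal E=\{\psi\in Z:\int V\psi=0\}$.

## 3. Waves emitted from a light cone

Fix $\varphi\in C_c^\infty(0,\infty)$ and put $K^\pm(t,x)=\int e^{-i\lambda t}\varphi(\lambda)G^\pm_\lambda(x)\lambda\,d\lambda$. By (2.1),
$$|K^\pm(t,x)|\lesssim g(|x|)\langle|x|\mp t\rangle^{-N},\qquad\|K^\pm(t)\|_1+\|\nabla K^\pm(t)\|_1\lesssim\langle t\rangle^a.\tag{3.1}$$

**Lemma 3.1.** Let $|F|\le1$ be supported in $B(z_0,R)$, $R\ge1$. Let $\tau\in\mathbb R$ and $\sigma\in\{0,\pm1\}$, and put $d=R+|z_0|$, $L=d+|\tau|$. Then for every $\varepsilon>0$,
$$\Big\|\int F(z)K^\pm(\tau+\sigma|z|,\cdot-z)\,dz\Big\|_1\lesssim R^{a+1+\varepsilon}L^a.$$

*Proof.* Let $k(t,\cdot)$ be the kernel of $e^{-it|\nabla|}\varphi(|\nabla|)$, so that $K^+-K^-=\pi ik$. By (3.1),
$$K^\pm(t)=\pm\pi i\,1_{\pm t>0}\,k(t)+O_{L^1}(1).$$
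The error contributes $O(R^n)$, and $R^n\le R^{a+1}L^a$. Absorbing the indicator into $F$, we may replace $K^\pm$ by $k$.

Suppose $\sigma=0$. The function then has $L^2$ norm $O(R^{n/2})$. Apply Cauchy–Schwarz on the shell $||x-z_0|-|\tau||\le2R$, which has measure $O(RL^{2a})$, and use (3.1) outside it. This proves the claim.

The case $\sigma=1$ reduces to $\sigma=-1$ by complex conjugation. Assume $\sigma=-1$.

*Step 1: angular decomposition.* Let $\nu$ run over a maximal $L^{-1/2}$-separated subset of $S^{n-1}$. Write $k=\sum k_\nu$ using an associated smooth partition of unity in $\hat\xi$. Put
$$\mathcal T(\nu,h)=\{x:|x\cdot\nu|\le h,\ |x^\perp|\le(Lh)^{1/2}\},$$
where $x^\perp$ is the component orthogonal to $\nu$. For $|t|\le L$, the integration by parts of Seeger, Sogge and Stein [SSS] gives
$$|k_\nu(t,x)|\lesssim L^{-a}\big(1+|x\cdot\nu-t|+L^{-1/2}|x^\perp|\big)^{-N}.\tag{3.2}$$
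In particular $\|k_\nu(t)\|_1\lesssim1$.

We make a Whitney decomposition of the pairs $(\nu,\hat z)$. Fix a dyadic $\theta_0\sim C_0R^{-1/2}$ with $C_0$ large. First take the pairs lying in equal or touching dyadic cubes of $\mathbb R^n$ of side $\theta_0$. For each $z$ there are $O((L/R)^a)$ such $\nu$. These pairs therefore contribute $O((L/R)^aR^n)=O(R^{a+1}L^a)$.

Every other pair lies in a unique product $\mathsf q\times \mathsf q'$ of dyadic cubes of side $\theta\in[\theta_0,2]$ which do not touch but whose parents do. Let $I_\theta$ be the contribution of side $\theta$. There are $O(1+\log R)$ values of $\theta$, so it suffices to bound each $I_\theta$.

*Step 2: the $L^2$ bound.* For a Schwartz function $h$ with $|\xi|\sim1$ on its support, let $v(t,z)=\int e^{i(z\cdot\xi-t|\xi|)}h(\xi)d\xi$. The energy identity in the cone $|z|\le t$ gives
$$\int_{|z|\le t}\big|\nabla_z[v(|z|,z)]\big|^2dz=\int_{|z|\le t}\big(|v_t|^2+|\nabla v|^2\big)(t,z)\,dz\lesssim\|h\|_2^2.$$
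Hence, for each $j$, the kernel $(\hat\xi_j-\hat z_j)e^{i(z\cdot\xi-|z||\xi|)}$ defines a bounded operator $L^2(|\xi|\sim1)\to L^2(dz)$.

On the piece belonging to $\mathsf q\times \mathsf q'$ some coordinate is separated, say $\hat\xi_j\ge s+\theta/2$ and $\hat z_j\le s$. The formula
$$(\hat\xi_j-\hat z_j)^{-1}=\int_0^\infty e^{-u(\hat\xi_j-s)}e^{-u(s-\hat z_j)}\,du$$
shows that the kernel $e^{i(z\cdot\xi-|z||\xi|)}$, restricted to this piece, has norm $O(\theta^{-1})$. The pieces have bounded overlap in $\xi$ and in $z$. Duality and Plancherel's theorem give
$$\|I_\theta\|_2\lesssim\theta^{-1}\|F\|_2\lesssim\theta^{-1}R^{n/2}.\tag{3.3}$$

*Step 3: the essential support.* Let $\Sigma$ be the union of the plates
$$z+(\tau-|z|)\nu+R^\varepsilon\mathcal T(\nu,1),\qquad z\in B(z_0,R),\quad|\nu-\hat z|\lesssim\theta.$$
By (3.2), $\|I_\theta\|_{L^1(\Sigma^c)}\lesssim L^a$. We claim that
$$|\Sigma|\lesssim R^{1+n\varepsilon}\theta^2L^{n-1}.\tag{3.4}$$

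Let $|t|\le L$ and $1\le h\le L$. The plates $t\nu+\mathcal T(\nu,h)$ are comparable when their directions differ by at most $(h/L)^{1/2}$. So if $\nu$ ranges over a cap of radius $\alpha\gtrsim(h/L)^{1/2}$, then
$$\Big|\bigcup_\nu\big(t\nu+CR^\varepsilon\mathcal T(\nu,h)\big)\Big|\lesssim R^{n\varepsilon}h(\alpha L)^{n-1}.$$
The directions occurring in $\Sigma$ lie in a cap of radius $O(\theta+R/d)$. There are two cases.

- Suppose $\theta^2\le R/d$. The vector $z-|z|\nu$ has size $O(d\theta^2)$ along $\nu$ and $O(d\theta)$ across it. Take $t=\tau$, $h=d\theta^2$ and $\alpha\sim(R/d)^{1/2}$.
- Suppose $\theta^2>R/d$. The centre of the plate is $z_0+(\tau-|z_0|)\nu+O(R)$. Translate by $z_0$ and take $t=\tau-|z_0|$, $h=R$ and $\alpha\sim\theta$.

Since $n\ge3$, in both cases $h\alpha^{n-1}\lesssim h\alpha^2\sim R\theta^2$. This proves (3.4).

By (3.3), (3.4) and Cauchy–Schwarz, $\|I_\theta\|_1\lesssim R^{(n+1)/2+n\varepsilon/2}L^a$. As $\varepsilon$ is arbitrary, the lemma follows. ∎

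**Proposition 3.2.** Let $\mathcal K(w,z)$ be $G^+_\lambda(w-z)$, or $G^-_\lambda(w-z)$, or a $\lambda$-independent kernel that is $O(|w-z|^{2-n})$. Let $|U|\le1$ be supported in $B(0,R)$, and let $\mu R\ge1$. Then
$$\int\Big|\int e^{i\lambda\tau}\varphi(\lambda/\mu)\,(\mathcal KUG^\pm_\lambda)(w,y)\,\lambda\,d\lambda\Big|dy\lesssim\mu^{-2}(\mu R)^{a+1+\varepsilon}\Big(1+\frac{|\tau|}{R+|w|}\Big)^a.$$

*Proof.* By scaling take $\mu=1$. For $\lambda\in\operatorname{supp}\varphi$, (2.1) lets us write
$$\mathcal K(w,z)=\int e^{i\lambda(s+\sigma|z-w|)}b(s,z)\,ds,\qquad|b(s,z)|\lesssim g(|z-w|)\langle s\rangle^{-N},$$
with $\sigma\in\{0,\pm1\}$. The variable $s$ only shifts $\tau$, and its rapid decay absorbs the shift. We apply Lemma 3.1 with the origin at $w$.

If $|w|\ge2R$, we obtain $|w|^{-a}R^{a+1+\varepsilon}(|w|+|\tau|)^a$.

If $|w|<2R$, each dyadic shell $|z-w|\sim r$ with $1\le r\lesssim R$ contributes $r^{1+\varepsilon}(r+|\tau|)^a$. The ball $|z-w|\le1$ contributes $\langle\tau\rangle^a$ by (3.1). The sum is $O(R^{1+\varepsilon}(R+|\tau|)^a)$. ∎

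## 4. A weighted Wiener algebra

Let $0<\mu\le1$. Constants in this section do not depend on $\mu$. For $F(\lambda)=\int e^{i\lambda t}m_F(dt)$ put
$$[F]_0=\|m_F\|,\qquad[F]=\int(1+\mu|t|)^a|m_F|(dt).$$
Both norms are submultiplicative, and $[F_1F_2]\lesssim[F_1][F_2]_0+[F_1]_0[F_2]$. If $F$ is supported in an interval of length $O(\mu)$ and $|F^{(k)}|\lesssim\mu^{-k}$ for all $k$, then
$$[e^{i\lambda r}F]_0\lesssim1,\qquad[e^{i\lambda r}F]\lesssim(1+\mu|r|)^a.\tag{4.1}$$

We always work on the support of an energy cutoff $\varphi$. A norm bound means that the object agrees on $\operatorname{supp}\varphi$ with one satisfying the bound. So we may freely insert a slightly wider cutoff $\tilde\varphi$.

Put $\rho(x)=(1+\mu|x|)^{-a}$ and $\omega(\tau,x)=1+(1+\mu|\tau|)^a\rho(x)$. For $\lambda$-dependent kernels $K,h$ and functions $u$, define
$$\|K\|_{\mathfrak B}=\sup_{\tau,x}\frac1{\omega(\tau,x)}\iint\omega(\tau+t,z)\,|m_{K(x,z)}|(dt)\,dz,$$
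$$\|h\|_{\mathcal Y}=\sup_{\tau,x}\frac1{\omega(\tau,x)}\int\Big|\int e^{i\lambda\tau}\varphi(\lambda)h(\lambda;x,y)\lambda\,d\lambda\Big|dy,$$
$$\|u\|_{\mathcal X}=\sup_x\big([u(x)]+[u(x)]_0/\rho(x)\big).$$
With the identity adjoined, $\mathfrak B$ is a Banach algebra under composition. Moreover,
$$\|K\|_{\mathfrak B}\sim\sup_x\int\Big([K(x,z)]_0+[K(x,z)]_0\frac{\rho(z)}{\rho(x)}+[K(x,z)]\rho(z)\Big)dz.\tag{4.2}$$
For the lower bound, take $\tau=0$ and let $\tau\to\infty$. For the upper bound, use $(1+\mu|\tau+t|)^a\lesssim(1+\mu|\tau|)^a+(1+\mu|t|)^a$.

Fubini's theorem and (4.2) give
$$\|Kh\|_{\mathcal Y}\le\|K\|_{\mathfrak B}\|h\|_{\mathcal Y},\qquad\|Ku\|_{\mathcal X}\lesssim\|K\|_{\mathfrak B}\|u\|_{\mathcal X}.$$
Taking $\tau=0$ shows that $\int\varphi h\,\lambda\,d\lambda$ has norm at most $2\|h\|_{\mathcal Y}$ on $L^\infty$. The same bound holds for its transpose on $L^1$.

**Lemma 4.1.** Write $r=|x-z|$.

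(i) Let $\mathcal K$ be symmetric, independent of $\lambda$, and $O(g(r))$. Then $\|\mathcal KV\|_{\mathfrak B}\lesssim1$. If $1+\mathcal KV$ is invertible on $L^\infty$, then also $\|(1+\mathcal KV)^{-1}\|_{\mathfrak B}\lesssim1$.

(ii) If $[\mathcal K(x,z)]_0+(1+\mu r)^{-a}[\mathcal K(x,z)]\lesssim g(r)\min(1,\mu\langle r\rangle)$, then $\|\mathcal KV\|_{\mathfrak B}\lesssim\mu^\delta$.

*Proof.* (i) An integral operator and its absolute value have the same norm on a weighted $L^\infty$ space. Also $\rho\sim\min(1,\mu^{-a}\langle x\rangle^{-a})$. By (4.2), a $\lambda$-independent integral operator is therefore $O(1)$ in $\mathfrak B$ if it is bounded on $L^\infty$ and on $\langle x\rangle^{-a}L^\infty$. By (2.2) this applies to $K=\mathcal KV$.

The operator $1+K$ is the transpose of $1+V\mathcal K$ on $L^1$. So $(1+K)^{-1}-1$ has the integral kernel $-(1+V\mathcal K)^{-1}(V\mathcal K(x,\cdot))(z)$. Finally,
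$$(1+K)^{-1}=\sum_{j<m}(-K)^j+(-K)^m(1+K)^{-1},$$
and $K^m$ maps $L^\infty$ to $\langle x\rangle^{-a}L^\infty$ once $m\delta\ge a$. Thus the inverse is bounded on both spaces.

(ii) We estimate the three terms in (4.2). The first is $O(\mu^\delta)$, because $\min(1,\mu\langle r\rangle)\le\mu^\delta\langle r\rangle^\delta$ and $\beta+a-\delta>n$. This also handles the second term when $\mu|x|\le1$, and the part $\mu r\le1$ of the third.

For the rest, use $|V(z)|\rho(z)\lesssim\mu^{\delta-a}\langle z\rangle^{\delta-a-\beta}$. If $\mu|x|\ge1$, then (2.2) gives $\int g(r)|V|\rho\,dz\lesssim\mu^{\delta-a}\langle x\rangle^{-a}\lesssim\mu^\delta\rho(x)$. If $\mu r\ge1$, then $[\mathcal K]\lesssim\mu^a$, and $\langle z\rangle^{\delta-a-\beta}$ is integrable. ∎

**Proposition 4.2.** For $\varphi\in C_c^\infty(0,\infty)$, $W\varphi(|\nabla|)$ is bounded on $L^p$ for $1\le p\le\infty$.

*Proof.* By a partition of unity, assume that $\varphi$ is supported in $|\lambda-\lambda_*|<\mu$, with $\mu$ small depending on $\lambda_*>0$. The kernels $G^\pm_\lambda-G^\pm_{\lambda_*}$ satisfy Lemma 4.1(ii). For $\mu r\ge1$ this follows from (2.1) and (4.1). For $\mu r\le1$ use $|\partial_\lambda^kG^\pm_\lambda|\lesssim g(r)\langle r\rangle^k$.

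Thus $G_\lambda^\pm V\in\mathfrak B$, and a Neumann series gives $B=(1+G^+_\lambda V)^{-1}\in\mathfrak B$. Summing Proposition 3.2 over dyadic pieces of $V$ gives $G_\lambda^\pm VG_\lambda^\pm\in\mathcal Y$. Here and below the signs are independent. Hence
$$G^\pm_\lambda VBG^\pm_\lambda=G^\pm_\lambda VG^\pm_\lambda-(G^\pm_\lambda VB)(G^+_\lambda VG^\pm_\lambda)\in\mathcal Y.$$
Since $VB$ is symmetric, (2.3) is bounded on both $L^\infty$ and $L^1$. ∎

## 5. Low energies

Fix a smooth nonincreasing $\chi_1$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put $\varphi_\mu(\lambda)=\chi_1(\lambda/\mu)-\chi_1(2\lambda/\mu)$. For a small dyadic $\mu_0$ put $\chi_0=\chi_1(\cdot/\mu_0)$, so that $\chi_0=\sum_{\mu\le\mu_0}\varphi_\mu$ on $(0,\infty)$, with $\mu$ dyadic. For $f\in L^1\cap L^\infty$, the series $\sum\varphi_\mu(|\nabla|)f$ converges in $L^p$ for $1<p\le\infty$.

We use §4 with $\varphi=\varphi_\mu$. We write $O(\mu^{s+})$ for $O(\mu^{s+\kappa})$ with *some* $\kappa>0$, and $O(\mu^{s-})$ for $O(\mu^{s-\kappa})$ with *every* $\kappa>0$.

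### 5.1. Splitting off the threshold

We use a finite-rank reduction in the spirit of [JNe]. Let $\psi_j$, $j\ge1$, be a real orthonormal basis of $\mathcal E$. If there is a resonance, add a real $\psi_0$ to obtain a basis of $Z$. Put $f_j=V\psi_j$ and $m_j=\int f_j$. Then $\langle x\rangle^\delta f_j\in L^1$. For $n=3,4$ we have $m_j=0$ for $j\ge1$, while $m_0\ne0$.

The matrix $\Gamma_{ij}=\langle f_i,\psi_j\rangle=-\int\nabla\psi_i\cdot\nabla\psi_j$ is invertible. Put
$$Q(x,z)=\sum(\Gamma^{-1})_{ij}\psi_i(x)\psi_j(z)=O(|x-z|^{2-n}).$$
Then $QV$ projects onto $Z$. Suppose $(1+(G_0+Q)V)u=0$. Pairing with the $f_j$ gives $QVu=0$. Hence $u\in Z$, and so $u=0$. Therefore $B_0=(1+(G_0+Q)V)^{-1}$ exists on $L^\infty$.

The kernels $D^\pm=G^\pm_\lambda-G_0$ satisfy Lemma 4.1(ii), by (2.1) and the small-argument Hankel expansion. Hence
$$\|D^\pm V\|_{\mathfrak B}\lesssim\mu^\delta,\qquad B:=(1+(G^+_\lambda+Q)V)^{-1}=B_0+O_{\mathfrak B}(\mu^\delta).\tag{5.1}$$
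Again $VB$ is symmetric. With $\eta_j^\pm=D^\pm f_j$, direct computation gives
$$B\psi_j=\psi_j-B\eta^+_j,\qquad\langle f_i,Bu\rangle=\langle f_i,u\rangle-\langle f_i,D^+VBu\rangle.\tag{5.2}$$
Define the symmetric matrix
$$M_{ij}=\Gamma_{ij}-\langle f_i,B\psi_j\rangle=\langle f_i,\eta_j^+\rangle-\langle f_i,D^+VB\eta_j^+\rangle.\tag{5.3}$$
Lemma 5.3 shows that $c=M^{-1}$ exists. The Woodbury identity then gives
$$(1+G^+_\lambda V)^{-1}=B+\sum c_{ij}\,B\psi_i\,\langle f_j,B\,\cdot\,\rangle.\tag{5.4}$$

Put $u_j^\pm=G^\pm_\lambda VB\psi_j$ and $v_j=(u^+_j-u^-_j)/(\pi i)$. By (2.3),
$$W\varphi_\mu(|\nabla|)=\varphi_\mu(|\nabla|)-\Omega^r_\mu-\Omega^s_\mu,\tag{5.5}$$
where
$$\Omega^r_\mu=\int\varphi_\mu G^+_\lambda VBE_\lambda\,\lambda\,d\lambda,\qquad\Omega^s_\mu(x,y)=\sum_{i,j}\int\varphi_\mu c_{ij}u^+_i(x)v_j(y)\,\lambda\,d\lambda.$$

### 5.2. The regular part

**Lemma 5.1.** For $1\le p\le\infty$, the operators $\Omega^r_\mu$ are uniformly bounded on $L^p$, and $\sum_\mu\Omega^r_\mu$ is bounded on $L^p$. Moreover,
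$$\|D^\pm VBG^\pm_\lambda\|_{\mathcal Y}\lesssim\mu^\delta.\tag{5.6}$$

*Proof.* Let $1_{\rm in}$ and $1_{\rm out}$ be the indicators of $\mu|x|\le1$ and $\mu|x|>1$. Let $\mathcal K\in\{G^\pm_\lambda,G_0,Q\}$. Summing Proposition 3.2 over dyadic $R\ge1/\mu$ gives
$$\|\mathcal KV1_{\rm out}G^\pm_\lambda\|_{\mathcal Y}\lesssim\mu^{\beta-2}\le\mu^\delta.$$
Since $B=1-B(G_\lambda^++Q)V$, it follows that $\|\mathcal KVB1_{\rm out}G^\pm_\lambda\|_{\mathcal Y}\lesssim\mu^\delta$.

By (3.1) and scaling, $\|1_{\rm in}G^\pm_\lambda\|_{\mathcal Y}\lesssim1$. Together with (5.1), these bounds prove (5.6) and
$$G^+_\lambda VBE_\lambda=G_0VB_01_{\rm in}E_\lambda+O_{\mathcal Y}(\mu^\delta).$$

The transpose of $G^+_\lambda VBE_\lambda$ is $(D^+-D^-)VBG_\lambda^+/(\pi i)$. So (5.6) gives $\|\Omega^r_\mu\|_{1\to1}\lesssim\mu^\delta$.

Next, $G_0VB_01_{\rm out}=(G_0-G_0VB_0(G_0+Q))V1_{\rm out}$. This has norm $O(\mu^\delta)$ on $L^\infty$, by (2.2) with $s=-\delta$. Therefore
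$$\Omega^r_\mu=G_0VB_0\,\varphi_\mu(|\nabla|)+O_{L^\infty\to L^\infty}(\mu^\delta).$$
The main terms sum to $G_0VB_0\chi_0(|\nabla|)$, which is bounded on $L^\infty$. Interpolation finishes the proof. ∎

### 5.3. The singular part

**Lemma 5.2.** Let $e_j=\max_\pm\|\eta_j^\pm\|_{\mathcal X}$. If $n\ge4$, then $e_j=O(\mu^{2-})$ for all $j$. If $n=3$, then $e_0\lesssim\mu$ and $e_j\lesssim\mu^2$ for $j\ge1$.

*Proof.* For a convolution kernel $F$ write $|F|_*=[F(x)]+[F(x)]_0/\rho(x)$, and let $r=|x|$. Use the Hankel expansion for $\mu r\le1$ and (2.1) for $\mu r\ge1$. For small $\kappa>0$ this gives
$$|D^\pm|_*\lesssim\mu^{2-\kappa}(1+r^{4-n-\kappa})\quad(n\ge4),$$
$$|D^\pm|_*\lesssim\mu,\qquad|\nabla D^\pm|_*\lesssim\mu^2\quad(n=3).$$

Let $0\le s<n$. Splitting at $|x-z|=|x|/2$ shows that
$$\int(1+|x-z|^{-s})\rho(x-z)|f_j(z)|\,dz\lesssim\rho(x).$$
The same holds with $\rho$ replaced by $1$. This settles every case except $n=3$, $j\ge1$.

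In that case $m_j=0$ and $|f_j|\lesssim\langle z\rangle^{-\beta-2}$. Hence $f_j=\operatorname{div}F_j$, where
$$F_j(z)=-z\int_1^\infty f_j(sz)s^2\,ds,\qquad|F_j(z)|\lesssim|z|^{-2}\langle z\rangle^{1-\beta}.$$
Apply the same splitting to $\eta_j^\pm=\nabla D^\pm*F_j$. ∎

**Lemma 5.3.** For a suitable choice of $\psi_0$ and small $\mu$, the matrix $M$ is invertible and $[c_{ij}]\lesssim\mu^{-2}$. If there is a resonance, then for $j\ge1$
$$[c_{00}-m_0^{-2}\lambda^{2-n}\vartheta]=O(\mu^{(2-n)+}),\qquad[c_{0j}]=\begin{cases}O(\mu^{-1}),&n=3,\\O(\mu^{-2+}),&n=4.\end{cases}$$
Here $\vartheta=-4\pi i$ if $n=3$. If $n=4$, then $\vartheta=(z_1-\log\lambda/(8\pi^2))^{-1}$ with a constant $z_1\notin\mathbb R$.

*Proof.* All errors are measured in $[\,\cdot\,]$. The last term in (5.3) is $O(\mu^\delta e_j)$. Let $G_1$ have kernel $-r/(8\pi)$ if $n=3$ and $-\log r/(8\pi^2)$ if $n=4$, and let $G_1=(-\Delta)^{-2}$ if $n\ge5$. The Hankel expansion and (2.1) give, for all $r>0$:

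- $n\ge5$: $D^+=\lambda^2G_1+O(\mu^3(1+r^{5-n}))$.
- $n=4$: $D^+=\lambda^2(z_0-\log\lambda/(8\pi^2))+\lambda^2G_1+O(\mu^2(\mu r)^\delta)$, with $z_0\notin\mathbb R$.
- $n=3$: $D^+=i\lambda/(4\pi)+O(\mu(\mu r)^\delta)$ and $\nabla D^+=\lambda^2\nabla G_1+O(\mu^2(\mu r)^\delta)$.

For $n=3$ and $j\ge1$ we use $f_j=\operatorname{div}F_j$ and $\langle z\rangle^\delta F_j\in L^1$. In every dimension we obtain
$$M_{ij}=\lambda^2\langle f_i,G_1f_j\rangle+O(\mu^{2+})\qquad(j\ge1).$$

The same kernel expansions hold pointwise at $\lambda=i\kappa$. So for $i,j\ge1$,
$$\langle f_i,G_1f_j\rangle=\lim_{\kappa\downarrow0}\kappa^{-2}\langle f_i,(G_0-(\kappa^2-\Delta)^{-1})f_j\rangle=\lim_{\kappa\downarrow0}\langle\psi_i,-\Delta(\kappa^2-\Delta)^{-1}\psi_j\rangle=\delta_{ij}.$$
Without a resonance, a Neumann series finishes the proof.

Suppose $n=4$ and there is a resonance. Add an element of $\mathcal E$ to $\psi_0$ so that $\langle f_0,G_1f_j\rangle=0$ for $j\ge1$. Then
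$$M=\lambda^2\operatorname{diag}(m_0^2/\vartheta,I)+O(\mu^{2+}),$$
with $z_1=z_0+m_0^{-2}\langle f_0,G_1f_0\rangle$. A Neumann series applies again.

Suppose $n=3$ and there is a resonance. Multiply $M$ on both sides by $\operatorname{diag}(\lambda^{-1/2},\lambda^{-1}I)$. The result is $\operatorname{diag}(im_0^2/(4\pi),I)+O(\mu^{0+})$, with off-diagonal blocks $O(\mu^{1/2})$. Its inverse also has off-diagonal blocks $O(\mu^{1/2})$. Undoing the scaling gives the claim. ∎

For functions $u(\lambda,x)$ put
$$\mathsf S(u)=\sup_x[u(x)],\qquad\mathsf I(u)=\sup_\tau(1+\mu|\tau|)^{-a}\Big\|\int e^{i\lambda\tau}\varphi_\mu u\,\lambda\,d\lambda\Big\|_1.$$
The kernel $k(x,y)=\int\varphi_\mu c(\lambda)u(x)v(y)\lambda\,d\lambda$ satisfies
$$\int|k|\,dx\le[c]\,\mathsf I(u)\,\mathsf S(v),\qquad\int|k|\,dy\le[c]\,[u(x)]\,\mathsf I(v).\tag{5.7}$$

**Lemma 5.4.** We have $\mathsf I(G_\lambda^\pm)\lesssim1$, $\mathsf S(E_\lambda)\lesssim\mu^{n-2}$, and
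$$\mathsf I(u^\pm_j-m_jG^\pm_\lambda)\lesssim\mu^\delta,\qquad\mathsf S(u^\pm_j+\psi_j)+\mathsf S(v_j)\lesssim e_j,\qquad\mathsf S(v_j-m_jE_\lambda)\lesssim\mu^\delta(\mu^{n-2}+e_j).$$

*Proof.* By (3.1), $\mathsf I(G^\pm_\lambda)\lesssim1$ and $\mathsf I(\nabla G^\pm_\lambda)\lesssim\mu$. By (2.1) and the smoothness of $E_1$, we have $\mathsf S(E_\lambda)\lesssim\mu^{n-2}$ and $\mathsf S(\nabla E_\lambda)\lesssim\mu^{n-1}$. So the difference between one of these kernels and its translate by $z$ gains a factor $\min(1,\mu|z|)$. Integrating against $f_j$ gives
$$\mathsf I(G^\pm_\lambda f_j-m_jG^\pm_\lambda)\lesssim\mu^\delta,\qquad\mathsf S(E_\lambda f_j-m_jE_\lambda)\lesssim\mu^{n-2+\delta}.$$

By (5.2) and the symmetry of $VB$,
$$u^\pm_j(y)=G^\pm_\lambda f_j(y)-\langle f_j,(D^+VBG^\pm_\lambda)(\cdot,y)\rangle,$$
$$u_j^\pm+\psi_j=\eta_j^\pm-G^\pm_\lambda VB\eta^+_j,\qquad v_j=E_\lambda f_j-E_\lambda VB\eta_j^+.$$
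Apply (5.6) to the first identity and (5.1) to the other two. ∎

For a scalar function $b$ define the model operator
$$\mathcal P[b](x,y)=\int_0^\infty b(\lambda)\lambda^{2-n}G^+_\lambda(x)E_\lambda(y)\,\lambda\,d\lambda.$$
Set $\vartheta=0$ if there is no resonance, and put $\Xi_\mu=\Omega^s_\mu-\mathcal P[\vartheta\varphi_\mu]$.

**Lemma 5.5.** $\|\Xi_\mu\|_{1\to1}=O(\mu^{0+})$ and $\|\Omega_\mu^s\|_{1\to1}\lesssim1$.

*Proof.* We use the first bound in (5.7) with Lemmas 5.2–5.4. In all cases $\mathsf I(u_i^+)\lesssim1$.

- If $n\ge5$, then $[c_{ij}]\lesssim\mu^{-2}$ and $\mathsf S(v_j)=O(\mu^{2+})$.
- If $n\le4$ and $i\ge1$, then $\mathsf I(u_i^+)\lesssim\mu^\delta$ and $[c_{ij}]e_j=O(\mu^{0-})$ for every $j$.
- If $i=0$ and $j\ge1$, then $[c_{0j}]e_j=O(\mu^{0+})$.
- If $i=j=0$, the three factors have sizes $\mu^{2-n}$, $1$ and $\mu^{n-2}$. Replace them successively by $m_0^{-2}\lambda^{2-n}\vartheta$, $m_0G^+_\lambda$ and $m_0E_\lambda$. Each replacement costs $O(\mu^{0+})$. What remains is $\mathcal P[\vartheta\varphi_\mu]$, which has norm $O(1)$. ∎

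## 6. The model operator

**Lemma 6.1.** Let $n\in\{3,4\}$. Let $b$ have bounded support and satisfy $|b^{(k)}(\lambda)|\le C_k\lambda^{-k}$. Then $\mathcal P[b]$ is of weak type $(1,1)$ and bounded on $L^p$ for $1<p<n/(n-2)$, with bounds depending only on $p$ and the $C_k$. In the resonant case, $\mathcal P[\vartheta\chi_0]$ is unbounded on $L^1$.

*Proof.* Let $r=|x|$ and $s=|y|$. Integration by parts bounds the part of the kernel with $\lambda\sim\mu$ by
$$C\mu^2r^{2-n}(1+\mu r)^{a-1}(1+\mu s)^{-a}\langle\mu(r-s)\rangle^{-N}.$$
Consider the blocks $r\in[2^j,2^{j+1})$, $s\in[2^{j-1},2^{j+2})$, $j\in\mathbb Z$.

Outside these blocks, summing in $\mu$ gives the bound $r^{2-n}\max(r,s)^{-2}$. By Hardy's inequalities this kernel is bounded on $L^p$ for $1<p<n/(n-2)$. Its part $r\le s$ is bounded on $L^1$. Its part $r\ge s$ maps $f$ to $O(|x|^{-n}\|f\|_1)$, and so has weak type $(1,1)$.

Inside the blocks, insert the leading Hankel asymptotics for $\mu\ge1/r$ and estimate directly for $\mu<1/r$. The kernel becomes
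$$C_n(rs)^{-a}\int_0^\infty e^{i\lambda(r-s)}b(\lambda)\,d\lambda+O\Big(r^{-n}+r^{-n}\sum_{\mu\ge1/r}\langle\mu(r-s)\rangle^{-N}\Big).$$
The error is $O(r^{-n}\log(2+r/|r-s|))$ and passes Schur's test. The main term applies the one-dimensional Mikhlin multiplier $1_{\lambda>0}b$ to $s^a\int_{S^{n-1}} f(s\nu)d\nu$. On each block the radial weights are essentially constant, and the blocks have bounded overlap. The weak and strong bounds follow.

For the last assertion we use the test functions of [CMY]. Let $\hat f(\eta)=\chi_0(|\eta|)-\chi_0(k|\eta|)$, so that $\|f\|_1\lesssim1$ uniformly in $k$. Near $\xi=0$, the Fourier transform of $\mathcal P[b]f$ is
$$(2\pi)^{-n}\int\frac{b(|\eta|)|\eta|^{2-n}\hat f(\eta)}{|\xi|^2-|\eta|^2}\,d\eta.$$
Hence $\|\mathcal P[b]f\|_1\gtrsim|\int b(|\eta|)|\eta|^{-n}\hat f\,d\eta|$. For $b=\vartheta\chi_0$ this grows like $\log k$ if $n=3$, and like $\log\log k$ if $n=4$. ∎

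## 7. Proof of Theorem A with a cutoff

By Proposition 4.2 it suffices to treat $T_0=W\chi_0(|\nabla|)$. By (5.5) and Lemma 5.1,
$$T_0=-\mathcal P[\vartheta\chi_0]-\sum_\mu\Xi_\mu+(\text{an operator bounded on every }L^p).\tag{7.1}$$

**The range $p\le2$.** Since $W$ is an isometry, (5.5) gives $\|\Omega^s_\mu\|_{2\to2}\lesssim1$. By Lemmas 5.5 and 6.1, the $\Xi_\mu$ are then uniformly bounded on $L^q$ for each $1<q<2$. Interpolating with Lemma 5.5 gives
$$\|\Xi_\mu\|_{q\to q}=O(\mu^{0+})\qquad(1\le q<2).\tag{7.2}$$
Now (7.1) and Lemma 6.1 give all assertions for $p\le2$, including the weak-type bound.

**Boundedness for $p>2$.** Let $P$ be the orthogonal projection onto $\mathcal E$. Since $\mathcal E\subset L^2\cap L^\infty$, for $p\ge2$ the projection $P$ is bounded on $L^p$ exactly when $\mathcal E\subset L^{p'}$.

Choose $\gamma_i\in C_c^\infty$ dual to the $\psi_i$, $i\ge1$, and put $\Pi=\sum_{i\ge1}\psi_i\langle\gamma_i,\cdot\rangle$. This projection onto $\mathcal E$ is bounded on $L^q$ for $5/3<q\le\infty$, by Lemma 2.1. Since $PW=0$ and $(1-P)\Pi=0$,
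$$T_0=(1-P)(1-\Pi)T_0.\tag{7.3}$$

Let $T_\mu=(1-\Pi)\Omega^s_\mu$. In $T_\mu$ we may replace $u_i^+$ by $u_i^++\psi_i$ for every $i\ge1$, because $(1-\Pi)\psi_i=0$. We then use the second bound in (5.7).

*No resonance.* We obtain
$$\|T_\mu\|_{\infty\to\infty}\lesssim\sum_{i,j}\mu^{-2}e_i\,\mathsf I(v_j)=O(\mu^{0-}).$$
Interpolating with (7.2) shows that $\sum_\mu\|T_\mu\|_{p\to p}<\infty$ for $2\le p<\infty$. If $\ell\ge1$, then $\mathsf I(v_j)\lesssim\mu^\delta$, so the sum also converges for $p=\infty$. Thus $(1-\Pi)T_0$ is bounded in these ranges.

By (7.3), $T_0$ is bounded on $L^p$ whenever $\mathcal E\subset L^{p'}$. For $p=\infty$, note that $\mathcal E\subset L^1$ implies $\ell\ge1$.

Let $\ell\in\{0,1\}$ and $p=n/(2-\ell)$. Then $\mathcal E\subset L^{p',\infty}\cap L^{p,1}$, so $P$ is bounded on $L^{p,1}$. Real interpolation and (7.3) give the Lorentz bound.

*Resonance, $n=3$.* The terms with $i\ge1$ contribute $O(1)$ to $\int|T_\mu(x,y)|dy$. For $i=0$ we use $[c_{0j}]\lesssim\mu^{-1}$ and $[u_0^+(x)]\lesssim\langle x\rangle^{-1}+\mu$. As $|\psi_i|\lesssim\langle x\rangle^{-1}$, applying $1-\Pi$ preserves the resulting bound:
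$$\int|T_\mu(x,y)|\,dy\lesssim1+(\mu|x|)^{-1}.$$
So $1_{\rm out}T_\mu$ is uniformly bounded on $L^2$ and $L^\infty$.

Since $T_\mu=T_\mu\tilde\varphi(|\nabla|)$, Bernstein's inequality gives $|T_\mu f(x)|\lesssim(\mu|x|)^{-1}\mu^{3/p}\|f\|_p$ for $\mu|x|\le1$. Hence $T_\mu$ is uniformly bounded on $L^p$ for $2\le p<3$. By Lemma 6.1, so is $(1-\Pi)\Xi_\mu$.

Interpolation with (7.2) makes the latter norms summable for $2\le p<3$. In this range $P$ is bounded, so (7.1) and (7.3) show that $T_0$ is bounded.

**Necessity without a resonance.** Suppose $T_0$ is bounded on $L^p$, where $2<p\le\infty$. It is also bounded on $L^{p'}$, so $T_0T_0^*$ is bounded on $L^p$.

Since $\beta>2$, $H$ has only finitely many negative eigenvalues. Choose $F\in C_c^\infty(\mathbb R)$ that vanishes at them and satisfies $F(\lambda^2)=\chi_0(\lambda)^2$. Intertwining and completeness give
$$P=F(H)-T_0T_0^*.$$
For bounded $V$ and $F\in C_c^\infty$, the operator $F(H)$ is bounded on all $L^p$, $1\le p\le\infty$ [JNa]. Thus $P$ is bounded on $L^p$, and $\mathcal E\subset L^{p'}$.

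**Necessity with a resonance.** Let $h=\sum_i(\Gamma^{-1})_{0i}f_i\in L^1\cap L^\infty$ and $\lambda=|\xi|$. By (5.2)–(5.4) and Lemma 5.3, as $\xi\to0$,
$$w(\xi):=\langle h,(1+G^+_\lambda V)^{-1}e^{ix\cdot\xi}\rangle=\sum_jc_{0j}\big(m_j+O(\lambda^\delta)\big)=m_0^{-1}\lambda^{2-n}\vartheta(\lambda)(1+o(1)).$$
For $\hat f\in C_c^\infty(\mathbb R^n\setminus0)$, (2.3) gives $\langle h,T_0f\rangle=(2\pi)^{-n}\int\chi_0w\hat f\,d\xi$.

Suppose $T_0$ is bounded on $L^p$ with $2<p<\infty$. This functional is then represented by an $L^{p'}$ function, so $\chi_0w\in L^p$ by Hausdorff–Young. That is false for $n=3$, $p\ge3$, and for $n=4$, $p>2$. Interpolation with $L^2$ excludes $p=\infty$. ∎

## 8. High energies in dimension three

Let $n=3$ and $2<\beta'<\beta$. To complete Theorem A, we show that $\sum_{\Lambda>\Lambda_0}W\varphi_\Lambda(|\nabla|)$ is bounded on $L^1$ and $L^\infty$ for large $\Lambda_0$, where $\Lambda$ is dyadic.

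Use the spaces of §4 with $\mu=1$ and $\varphi=\varphi_\Lambda$. The formula $G^\pm_\lambda=e^{\pm i\lambda r}/(4\pi r)$, Lemma 4.1(ii) and Proposition 3.2 give
$$\|G^\pm_\lambda U\|_{\mathfrak B}\lesssim\|\langle x\rangle^{\beta'}U\|_\infty,\qquad\|G^\pm_\lambda UG^\pm_\lambda\|_{\mathcal Y}\lesssim_\varepsilon\Lambda^\varepsilon\|\langle x\rangle^{\beta'}U\|_\infty.\tag{8.1}$$
We claim that for some $\kappa>0$,
$$\|G^\pm_\lambda VG^+_\lambda V\|_{\mathfrak B}+\Big\|\int\varphi_\Lambda G^\pm_\lambda VG^+_\lambda VG^\pm_\lambda\,\lambda\,d\lambda\Big\|_{\infty\to\infty}\lesssim\Lambda^{-\kappa}.\tag{8.2}$$

By (8.1), replacing $V$ by $V'=V1_{B(0,R)}$ costs $O(\Lambda^\varepsilon R^{\beta'-\beta})$. With $\varphi$ equal to $\varphi_\Lambda$ or its wider version, write
$$\varphi(\lambda)(G^\pm_\lambda V'G^+_\lambda V')(x,w)=\int e^{i\lambda t}h_x(t,w)\,dt.$$
For $k\le2$ and $\lambda\ge1$ we have
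$$\|\partial_\lambda^kG^+_\lambda\|_{L^2(B(0,R))\to L^2(B(0,R))}\lesssim R^C\lambda^{-1},\qquad\|\partial^k_\lambda(e^{\mp i\lambda|x|}G^\pm_\lambda(x-\cdot))\|_{L^2(B(0,R))}\lesssim R^C\langle x\rangle^{-1}.$$
The first is the standard high-energy resolvent bound [A, JK], and the second is immediate. Plancherel's theorem in $\lambda$ and Cauchy–Schwarz in $t$ give
$$\int\langle t\mp|x|\rangle\,\|h_x(t)\|_2\,dt\lesssim R^C\Lambda^{-1/2}\langle x\rangle^{-1}.\tag{8.3}$$
Since $h_x(t)$ is supported in $B(0,R)$, (4.2) bounds the first term of (8.2), for $V'$, by $CR^C\Lambda^{-1/2}$.

The kernel in the second term, as a function of $y$, is a constant times $\int\cos(t|\nabla|)h_x(t)\,dt$, taken over a half-line. By Huygens' principle the integrand is supported in $||y|-|t||\le R$. Its $L^1$ norm is therefore at most $CR^{1/2}(R+|t|)\|h_x(t)\|_2$. By (8.3), this term is also $O(R^C\Lambda^{-1/2})$.

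Choose $R$ to be a small power of $\Lambda$, and then choose $\varepsilon$ small. This proves (8.2).

For large $\Lambda$, it follows that
$$B=(1+G_\lambda^+V)^{-1}=(1-G^+_\lambda V)(1-(G^+_\lambda V)^2)^{-1}$$
is $O(1)$ in $\mathfrak B$. Write
$$G^\pm_\lambda VBG^\pm_\lambda=G^\pm_\lambda VG^\pm_\lambda-G^\pm_\lambda VG^+_\lambda VG^\pm_\lambda+(G^\pm_\lambda VG^+_\lambda V)B(G^+_\lambda VG^\pm_\lambda).$$
By (8.1), (8.2) and transposition, the last two terms contribute $O(\Lambda^{-\kappa/2})$ to (2.3) on both $L^1$ and $L^\infty$. These contributions are summable.

The first terms sum to $W^{(1)}(1-\chi_1(|\nabla|/\Lambda_0))$, where $W^{(1)}=\int_0^\infty G_\lambda^+VE_\lambda\lambda\,d\lambda$ is the first Born term. Yajima's reflection formula ([Y1]; see also [BS]) gives, for $1\le p\le\infty$,
$$\|W^{(1)}\|_{p\to p}\lesssim\|\mathcal L\|_{L^1(\mathbb R\times S^2)},\qquad\mathcal L(t,\nu)=\int_0^\infty e^{its}\hat V(s\nu)s\,ds.$$
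For a dyadic piece $V_j$ supported in $|x|\le2^j$, Plancherel's theorem and Hardy's inequality give $\|\mathcal L\|_2+2^{-j}\|t\mathcal L\|_2\lesssim\|V_j\|_2$. Hence $\|\mathcal L\|_1\lesssim2^{j/2}\|V_j\|_2\lesssim2^{j(2-\beta)}$, which is summable. Theorem A is proved. ∎

## 9. Proof of Theorem B

**The potential.** We use sparse oscillating shells of Wigner–von Neumann type. Fix a nonzero $\zeta\in C_c^\infty(1,3/2)$ with $0\le\zeta\le1$. Choose $k_j\in\{1,\frac12,\frac13,\dots\}$ and $0<\epsilon_j\le1/18$ such that $\epsilon_j\to0$ and
$$\sum_{j:\,k_j=k}\epsilon_j=\infty\qquad\text{for every }k\in\{1,\tfrac12,\tfrac13,\dots\}.$$
For rapidly increasing $R_j$ put
$$V=\sum_jw_j,\qquad w_j(r)=\epsilon_jR_j^{-a-1}\zeta(r/R_j)\cos(2k_jr).$$
This $V$ has the stated decay, and we may assume $\int_0^\infty|V|dr\le1$.

Also $|V|\le1/(8r^2)$, so $H\ge-\Delta/2$ by Hardy's inequality. For $\psi\in Z$, integration by parts with a cutoff gives $\int(|\nabla\psi|^2+V|\psi|^2)=0$. Hence $Z=\{0\}$.

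**Radial scattering.** Let $\Phi(r,\lambda)$ be the radial solution of $H\Phi=\lambda^2\Phi$ with $\Phi(0,\lambda)=1$. Let $h$ be the Riccati–Hankel solution of $-h''+a(a-1)s^{-2}h=h$ for which $e^{-is}h(s)-1$ is a symbol of order $-1$ at infinity. Variation of constants gives
$$r^a\Phi=\alpha\,\overline{h(\lambda r)}+\bar\alpha\,h(\lambda r),\qquad\partial_r\alpha=\frac{i}{2\lambda}V\,\big(\alpha|h|^2+\bar\alpha h^2\big).\tag{9.1}$$
Let $J_0(\lambda)\ne0$ be the value of $\alpha$ near $r=0$, and let $J(\lambda)$ be its limit at infinity. By Gronwall's inequality, $|J|\sim1$ on compact subsets of $\lambda>0$, uniformly in the construction.

By (2.3), $W$ sends the free radial solution to the multiple of $\Phi$ with the same incoming part. So for radial $f$ with $\hat f\in C_c^\infty(\mathbb R^n\setminus0)$,
$$Wf(x)=(2\pi)^{-n}\int\frac{J_0}{J}(|\xi|)\,\Phi(|x|,|\xi|)\,\hat f(\xi)\,d\xi.\tag{9.2}$$

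**Test functions.** For each $k$ fix $\gamma_k\in C_c^\infty(0,2k)$ with $\gamma_k(k)=1$, and let $\hat\phi_k(\xi)=\gamma_k(|\xi|)$. Put
$$g_j(x)=(r/R_j)^{-a}\zeta(r/(2R_j))e^{ik_jr}.$$
These functions have disjoint supports and $|g_j|\le1$. With $k=k_j$, define
$$X_j=\int(W\phi_k)\,\bar g_j\,dx,\qquad Y_j=(W\gamma_k(|\nabla|)g_j)(0).$$
We will choose the $R_j$ so that
$$|X_j|\ge c_k\epsilon_j,\qquad|Y_j|\ge c_k\epsilon_j,\tag{9.3}$$
where $c_k>0$ depends only on $k=k_j$.

This proves the theorem. Given $\chi$, take $k$ with $\chi=1$ on $[0,2k]$. Since $\sum_{k_j=k}|X_j|=\infty$, the function $W\chi(|\nabla|)\phi_k=W\phi_k$ is not in $L^1$.

Next take finite sums of the corresponding $g_j$, with unimodular coefficients chosen to align the $Y_j$. These sums are bounded by $1$. Their images under $W\gamma_k(|\nabla|)=W\chi(|\nabla|)\gamma_k(|\nabla|)$ are continuous and arbitrarily large at $0$. So $W\chi(|\nabla|)$ is unbounded on $L^\infty$.

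**Proof of (9.3).** Suppose $R_1,\dots,R_{j-1}$ have been chosen. Let $J$ belong to $\sum_{i<j}w_i$ and $\tilde J$ to $\sum_{i\le j}w_i$. We first compute $X_j$ and $Y_j$ for the latter potential. Drop the index $j$ and put
$$\sigma=R(\lambda-k),\qquad\Theta(\sigma)=\int\zeta(s)e^{2i\sigma s}ds.$$
We have $\int|w|dr\lesssim R^{-a}$ and $2a\ge a+1$. One iteration of (9.1) therefore gives, uniformly on $\operatorname{supp}\gamma_k$,
$$\tilde J=J+\frac{i\epsilon}{4\lambda}R^{-a}\bar J\,\Theta(\sigma)+O(R^{-a-1}).\tag{9.4}$$

The function $g$ is supported beyond the potential. So (9.1), (9.2) and non-stationary phase give, as $R\to\infty$,
$$X=C_nR^{a+1}\int\gamma_kJ_0\frac{\overline{\tilde J}}{\tilde J}\,q\,\lambda^{n-1}d\lambda+o(1),\qquad Y=C_nR^{a+1}\int\gamma_k\frac{J_0^2}{\tilde J}\,\bar q\,\lambda^{n-1}d\lambda+o(1).$$
Here $C_n>0$ and
$$q(\lambda)=\int h(2R\lambda s)e^{-2iRks}\zeta(s)\,ds=\Theta(\sigma)+O(R^{-1}\langle\sigma\rangle^{-2}).$$

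If $\tilde J$ is replaced by $J$, both expressions tend to zero. Indeed, $J$ is smooth and independent of $R$, so we may integrate by parts in $\lambda$ against $h(2R\lambda s)$ arbitrarily often.

Now insert (9.4) and use $d\lambda=d\sigma/R$. With $J$ and $J_0$ evaluated at $k$,
$$X\to-\frac{i\epsilon}4C_nk^{n-2}J_0\int\big(|\Theta|^2+(\bar J/J)^2\Theta^2\big)d\sigma,\qquad Y\to-\frac{i\epsilon}4C_nk^{n-2}\frac{J_0^2\bar J}{J^2}\int|\Theta|^2d\sigma.$$
We have $\int\Theta^2d\sigma=\pi\int\zeta(s)\zeta(-s)ds=0$. Hence $|X|,|Y|\ge2c_k\epsilon$ for large $R$.

Finally, later shells do not change $\Phi$ on $\operatorname{supp}g_j$. On $\operatorname{supp}\gamma_{k_j}$ they change $J$ by $O(\sum_{i>j}R_i^{-a})$. By (9.2), we can choose each later $R_i$ so large that it changes $X_j$ and $Y_j$ by at most $2^{-i}c_{k_j}\epsilon_j$ for all $j<i$. Then (9.3) holds for the full potential. ∎
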